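\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.6em}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cP}{\mathcal P}
\newcommand{\oX}{\overline X}
\newcommand{\tX}{\widetilde X}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{Re}
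\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Pluriharmonic maps with irregular singularities]{Pluriharmonic maps into Euclidean buildings\\ with prescribed irregular singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Pluriharmonic map, Bruhat--Tits building, Stokes filtration, semistability, Bogomolov--Gieseker inequality}

\begin{abstract}
Let $X$ be the complement of a simple normal crossing divisor in a compact K\"ahler manifold, and let $\pi_1(X)$ act on a locally finite Euclidean building. We prescribe the behavior of an equivariant map at infinity by Stokes data, with poles of any order and with real weights. A pluriharmonic map with this behavior exists if and only if the data satisfy a semistability condition and one intersection number vanishes. Conversely, every equivariant pluriharmonic map of polynomial growth arises in this way after a generically finite base change. The maps of logarithmic energy growth constructed by Brotbek, Daskalopoulos, Deng and Mese correspond to trivial Stokes data.
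\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main theorem}
Gromov and Schoen \cite{GS92} constructed equivariant pluriharmonic maps from universal covers of compact K\"ahler manifolds to Bruhat--Tits buildings. Brotbek, Daskalopoulos, Deng and Mese \cite[Theorem A]{BDDM} extended the construction to smooth quasi-projective varieties, for Zariski dense representations into semisimple groups over non-archimedean local fields. Deng and Mese \cite{DM24} then treated reductive groups. For maps of finite energy, see also \cite{BBT24} and \cite{BDM24}; the latter allows buildings which are not locally finite. In all these results the map has the slowest growth that the local monodromy permits.

Over $\C$ the slowest growth is one case of a larger theory. Simpson \cite{Sim90} and Mochizuki \cite{Moc09} prescribed the growth of a pluriharmonic metric by real weights; see \cite{JL26} for a recent K\"ahler version on the Higgs side. Biquard and Boalch \cite{BB04} and Mochizuki \cite{Moc11} allowed irregular singularities. For buildings, the closest result we know is that of Gupta and Wolf \cite{GW16}, who prescribe poles of higher order for harmonic maps from punctured Riemann surfaces to the trees dual to measured foliations. We solve the corresponding problem in every dimension and every rank.

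Let $(\oX,\omega_0)$ be a compact connected K\"ahler manifold of dimension $n$, let $\Sigma=\sum\Sigma_j$ be a non-empty simple normal crossing divisor, and put $X=\oX\setminus\Sigma$ and $\Gamma=\pi_1(X)$. Let $\Delta$ be a locally finite Euclidean building with model space $\fa$ and finite Weyl group $W$. A \emph{chart} is a parametrization $\iota:\fa\to\Delta$ of an apartment. We fix any homomorphism $\varrho:\Gamma\to\operatorname{Aut}(\Delta)$. The main example is a representation into $G(K)$, where $G$ is connected reductive over a non-archimedean local field $K$ and $\Delta$ is its enlarged building.

At $x\in\Sigma$, choose coordinates $(z_1,\dots,z_l,z')$ with $\Sigma=(z_1\cdots z_l=0)$, and write $z_j=e^{-w_j}$ and $w_j=t_j+\sqrt{-1}\,\theta_j$. A \emph{sector} at $(x,\theta^0)$, where $\theta^0\in\R^l$, is a set
\[
\{t_j>1/\ep,\ |\theta_j-\theta_j^0|<\ep\ (1\le j\le l),\ |z'|<\ep\},
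\]
lifted to the universal cover $\tX$. An \emph{exponent} at $x$ is a function
\[
f=\re\varphi+\sum_{j=1}^l\lambda_jt_j ,
\]
where $\lambda_j\in\fa$, and $\varphi$ is an $\fa\otimes\C$-valued meromorphic germ in $z_1^{1/q},\dots,z_l^{1/q},z'$ with poles along $\Sigma$, for some $q\ge1$. The $\lambda_j$ are its \emph{weights}. Real-valued exponents are defined in the same way. We call $f$ \emph{trivial} if $\varphi$ is holomorphic and all weights vanish. We call $f$ \emph{good} if, for each root $\alpha$, the function $\alpha(\varphi)$ is either holomorphic or equal to $z^{-\kappa}$ times a unit, with $0\neq\kappa\in\mathbb Q_{\ge0}^l$.

\begin{dfn}[Stokes map]
A continuous $\varrho$-equivariant map $v:\tX\to\Delta$ is a \emph{Stokes map} if for every $(x,\theta^0)$ there are a good exponent $f$ and a chart $\iota$ such that $d(v,\iota\circ f)$ is bounded on a sector at $(x,\theta^0)$. Such a chart is called \emph{adapted}.
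\end{dfn}

Only the class of $v$ up to bounded distance matters. For $G=\mathrm{GL}_r$, a Stokes map is a family of norms on a $K$-local system, comparable on each small sector to $\max_k|x_k|e^{f_k}$ in some flat basis. Its class is determined by the filtration of flat sections by their growth. This is a Stokes filtration \cite{Sab13}, refined by Simpson's weights.

The exponent of $v$ at $x$ is unique up to $W$ and trivial exponents (Lemma \ref{lem:piece}). Hence $|\lambda_j|$ is constant along $\Sigma_j$, and $\la\lambda_j,\lambda_k\ra$ is locally constant along $\Sigma_j\cap\Sigma_k$. We set
\[
Q(v)=\sum_j|\lambda_j|^2\,\Sigma_j^2\cdot[\omega_0]^{n-2}+\sum_{j\ne k}\int_{\Sigma_j\cap\Sigma_k}\la\lambda_j,\lambda_k\ra\,\omega_0^{n-2},
\]
and $Q(v)=0$ if $n=1$. This number plays the role of the parabolic second Chern character.

Let $\zeta\in\partial\Delta$ be a point at infinity fixed by $\Gamma$, with Busemann function $b_\zeta$. There is a continuous function $g$ on $\tX$ such that $g-b_\zeta\circ v$ is bounded and $\Gamma$-invariant, and $dd^cg\ge-C\omega_0$. The \emph{slope}
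\[
\mu(\zeta)=\int_Xdd^cg\wedge\omega_0^{n-1}\in\R\cup\{+\infty\}
\]
does not depend on $g$. When finite, it equals $2\pi\sum\mu_j\,\Sigma_j\cdot[\omega_0]^{n-1}$, where $\mu_j$ is the weight of $b_\zeta\circ v$ along $\Sigma_j$. These facts are proved in \S\ref{sec:slopes}. We call $\zeta$ \emph{compatible} with $v$ if all adapted charts can be chosen with $\zeta$ in the boundary of their apartments.

\begin{dfn}[Semistability]\label{def:ss}
A Stokes map is \emph{semistable} if every $\Gamma$-fixed point $\zeta\in\partial\Delta$ has $\mu(\zeta)\ge0$, and is compatible with $v$ whenever $\mu(\zeta)=0$.
\end{dfn}

The compatibility clause is automatic when $\Sigma$ is smooth, in particular for curves (Lemma \ref{lem:slope}). The whole condition is empty if $\Gamma$ fixes no point at infinity.

\begin{thmx}\label{A}
Let $v:\tX\to\Delta$ be a Stokes map.
\begin{enumerate}
\item If $v$ is semistable, then $Q(v)\le0$.
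\item There is a $\varrho$-equivariant pluriharmonic map $u:\tX\to\Delta$ at bounded distance from $v$ if and only if $v$ is semistable and $Q(v)=0$.
\item Such a map is locally Lipschitz and harmonic for every K\"ahler metric. Two such maps are at constant distance. Near each point of a dense open set, they differ by a translation in a common apartment.
\end{enumerate}
\end{thmx}

The obstruction $Q$ can be non-zero for any $\varrho$. For instance, let $\Sigma$ be the exceptional curve of the blow-up of a surface at a point. Then $\varrho$ is trivial near $\Sigma$, and a map with exponent $\lambda t_1$ in a single chart has $Q=-|\lambda|^2$.

Our second theorem shows that Stokes maps account for all pluriharmonic maps of moderate growth. A map has \emph{polynomial growth} if, on small sectors, its distance to a base point is bounded by a negative power of the distance to $\Sigma$. An \emph{alteration} is a surjective, generically finite holomorphic map $\pi:\overline Y\to\oX$ from a compact connected K\"ahler manifold, such that $\pi^{-1}(\Sigma)$ is a simple normal crossing divisor.

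\begin{thmx}\label{B}
Let $v:\tX\to\Delta$ be a locally Lipschitz $\varrho$-equivariant map of polynomial growth. Then $v$ is at bounded distance from a $\varrho$-equivariant pluriharmonic map if and only if, for some alteration $\pi$, the pullback $\pi^*v$ is a semistable Stokes map with $Q(\pi^*v)=0$.
\end{thmx}

The maps in question can have energy density with poles of arbitrary order, so the boundary terms in the Bochner formula cannot be discarded on account of their size. We compose the map with a retraction onto an apartment. This preserves the pullback metric and writes the map as a pluriharmonic function plus a bounded function with superharmonic components. The large terms can then be integrated by parts exactly.

Several other ideas are borrowed. Exhaustion by Dirichlet problems is used in \cite{Don92,GW16}, and extracting a destabilizing object from a divergent sequence is the usual strategy in the Kobayashi--Hitchin correspondence. The monotone paths of \S\ref{sec:converse} are a version of the non-critical paths of \cite{KNPS15}; see also \cite{KLP18}. We use spectral covers as in \cite{Eys04,DM24}. The uniqueness statement in Theorem \ref{A} extends \cite[Theorem B]{DM24}.

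Our proofs use local finiteness of $\Delta$. When $\Sigma$ has crossings, we do not know whether the compatibility clause of Definition \ref{def:ss} follows from the inequalities $\mu\ge0$ together with $Q=0$.

\subsection{An application}
In the setting of \cite{BDDM} no stability condition is needed, and the polar parts $\varphi$ meet no obstruction. Recall that a pluriharmonic map $u$ has a holomorphic $\fa\otimes\C$-valued $1$-form $\partial u$, defined up to $W$.

\begin{corx}\label{C}
Let $G$ be a connected semisimple group over a non-archimedean local field $K$, let $\varrho:\Gamma\to G(K)$ be Zariski dense, and let $v$ be a Stokes map into the building of $G$. Assume that $Q(v)=0$; this holds if $n=1$ or if all weights vanish. Then there is an equivariant pluriharmonic map $u$ at bounded distance from $v$, and the following hold.
\begin{enumerate}
\item After an alteration $\pi$, the form $\partial u$ has a single-valued meromorphic branch. Near each boundary point, this branch is $\partial(\pi^*f)$ plus a logarithmic form with purely imaginary residues, where $f$ is an exponent of $v$.
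\item Stokes maps with trivial exponents exist, and for them $u$ has logarithmic energy growth. That is, on a holomorphic disk meeting $\Sigma$ only at $0$, the energy of $u$ on $\{r<|z|<\frac12\}$ is $\frac{L^2}{2\pi}\log\frac1r+O(1)$, where $L$ is the translation length of the monodromy.
\end{enumerate}
\end{corx}

Part (ii) recovers the existence theorem of \cite{BDDM}.

\subsection{Notation and Convention}
\begin{enumerate}[label=(\arabic*)]
\item We put $d^c=\sqrt{-1}(\bar\partial-\partial)$, so that $d^ct_j=d\theta_j$ and $d^c\theta_j=-dt_j$. For an $\fa$-valued function $F$ we put $\beta_F=\la dF\wedge d^cF\ra$.
\item For a polydisk $U$ centered on $\Sigma$ we put $U^*=U\setminus\Sigma$. We fix one $q$ for all exponents of a given Stokes map. A function or form is \emph{smooth} at a point of $\Sigma$ if it is smooth in the variables $z_j^{1/q},z'$.
\item A \emph{ray} in a sector is a path $t=t^0+rs$, $r\to\infty$, with $s\in\R_{>0}^l$ and with $\theta,z'$ fixed.
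\item $B_r\subset\fa$ is the ball of radius $r$, and $\pr_V$ is the orthogonal projection onto $V$.
\end{enumerate}

\section{Preliminaries}

\subsection{Euclidean buildings}
A building will mean the product of a Euclidean space and a locally finite polysimplicial Euclidean building, not necessarily thick, with its complete system of apartments. Charts may be precomposed with any element of $W\rtimes\fa$, and automorphisms are isometries which preserve the set of charts. A \emph{face} of $\fa$ is a non-empty set obtained by prescribing the sign $+$, $0$ or $-$ of every root. Open faces are \emph{chambers}. We write $\iota_\infty(\xi)$ for the endpoint of $s\mapsto\iota(s\xi)$, and call $W\xi$ its type when $|\xi|=1$. We use the following standard facts \cite{AB08,KL97,Par00}.

\begin{enumerate}[label=(B\arabic*)]
\item Two cells, or a cell and a chamber at infinity, lie in a common apartment. Transition maps between charts are restrictions of elements of $W\rtimes\fa$. The set where two charts coincide is a finite intersection of half-spaces $\{\alpha\le c\}$ with $\alpha$ a root.
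\item A convex subset isometric to a subset of a Euclidean space lies in an apartment \cite[Theorem 11.53]{AB08}. So an isometric embedding of a convex subset of $\fa$ which agrees with a chart on a non-empty open set extends to a chart.
\item Let $V$ be an intersection of root hyperplanes. The union $P$ of the flats parallel to $\iota(V)$ is a building $V\times\Delta'$ whose roots are those vanishing on $V$ \cite[\S4.8]{KL97}. It is also the parallel set of $\iota(\R\xi)$, for $\xi$ in any face spanning $V$. We write $p\mapsto p+a$ for the translation of $P$ by $a\in V$.
\item The angles between rays of two given types form a finite set \cite[\S4.1]{KL97}.
\item Every automorphism attains its minimal displacement \cite[\S4]{Par00}.
\end{enumerate}

If $\zeta$ has type $W\xi$, then $b_\zeta\circ\iota$ is convex, and by (B1) it is affine on each cell with gradient in $-W\xi$. It is therefore the maximum of finitely many affine functions, each of which equals it on some open set. We call them its \emph{pieces}. It breaks only along finitely many hyperplanes $\{\alpha=c\}$.

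\begin{lem}\label{lem:entry}
Let $\zeta=\iota_\infty(\xi)$ with $|\xi|=1$, and let $P$ be the parallel set of $\iota(\R\xi)$. The ray from any $p\in\Delta$ to $\zeta$ enters $P$ within time $C\,d(p,P)$, where $C$ depends only on $\xi$.
\end{lem}

\begin{proof}
Let $\zeta'=\iota_\infty(-\xi)$. The function $b_\zeta+b_{\zeta'}$ is $2$-Lipschitz and takes its minimum on $P$. Its right derivative along the ray is $-1-\cos\angle(\zeta,\zeta')$. Outside $P$ this angle is less than $\pi$, so by (B4) the derivative is at most a negative constant.
\end{proof}

Let $p_s$ be the point at time $s$ on this ray. The \emph{retraction} $R:\Delta\to P$ is defined by $R(p)=p_s-s\xi$ for large $s$. It is $1$-Lipschitz, and $R(p)=R(p')$ if and only if $p_s=p'_s$ for large $s$. By Lemma \ref{lem:entry}, one value of $s$ serves on a whole bounded set. Consequently $R\circ\iota'$ is a chart of $P$ whenever $\iota'_\infty(\xi)=\zeta$, and $R$ maps the parallel set of any line ending at $\zeta$ isomorphically onto $P$. If a unit vector $\xi'$ lies in a closed chamber with $\xi$, then $b_{\iota_\infty(\xi')}$ decreases at the rate $\la\xi,\xi'\ra$ along every ray to $\zeta$, by (B1). Hence
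\begin{equation}\label{eq:bR}
b_{\iota_\infty(\xi')}\circ R=b_{\iota_\infty(\xi')}.
\end{equation}
If $\xi$ lies in a chamber $\fc$, then $P=\iota(\fa)$, and we put $r_{\iota,\fc}=\iota^{-1}\circ R:\Delta\to\fa$.

\begin{lem}\label{lem:retr}
\begin{enumerate}
\item For a unit vector $\xi\in\overline\fc$, the function $-\la\xi,r_{\iota,\fc}\ra$ is a Busemann function of $\iota_\infty(\xi)$. On each cell, $r_{\iota,\fc}$ is the inverse of a chart.
\item The value $r_{\iota,\fc}(p)$ depends only on the restriction of $\iota$ to the ball of radius $C\,d(p,\iota(a))+1$ about any given point $a$.
\item Let $\fc,\fc'$ be adjacent along $\ker\alpha$. Then $r_{\iota,\fc}-r_{\iota,\fc'}$ is orthogonal to $\ker\alpha$. On the open set where it is non-zero, $\alpha(r_{\iota,\fc}+r_{\iota,\fc'})$ is locally constant.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{eq:bR} and (B1). For (ii), fix a unit vector $\xi\in\fc$. The ray from $p$ enters $\iota(\fa)$ and runs for a positive time inside the image of the ball. If $\iota'=\iota$ on the ball, continuing this ray in $\iota'$ gives the ray to $\iota'_\infty(\xi)$.

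For (iii), by \eqref{eq:bR} both maps factor through a retraction onto the parallel set of $\iota(\ker\alpha)$. This set is the product of $\ker\alpha$ and a tree. A point of the tree at distance $h$ from the given line, with foot $s$, is sent by the two retractions to $s-h$ and $s+h$. The foot is locally constant where $h>0$.
\end{proof}

\begin{lem}\label{lem:charts}
\begin{enumerate}
\item Let $a_k\in\fa$ be a sequence along which each root is bounded or tends to $\pm\infty$, and let $\tau$ be the face with the corresponding signs $0,\pm$. If $d(\iota(a_k),\iota'(a_k))$ is bounded, then $\iota_\infty=\iota'_\infty$ on $\tau$.
\item Suppose that $b_\zeta\circ\iota+\la\xi,\cdot\ra$ is constant on a non-empty open convex set $Z$. Then there is a chart $\iota'$ with $\iota'=\iota$ on $Z$ and $\iota'_\infty(\xi)=\zeta$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\xi\in\tau$ be a unit vector, and let $-\sigma\xi$, with $\sigma\in W$, be the gradient of a piece of $b_{\iota_\infty(\xi)}\circ\iota'$. The hypothesis shows that $\la\xi-\sigma\xi,a_k\ra$ is bounded above. We can write $a_k=s_k\xi+a_k'+O(1)$ with $s_k\to\infty$ and $a'_k\in\tau$. Since $\la\xi-\sigma\xi,a'_k\ra\ge0$, we get $\la\xi-\sigma\xi,\xi\ra\le0$, so $\sigma\xi=\xi$. Thus the function is affine with gradient $-\xi$, and $\iota'_\infty(\xi)=\iota_\infty(\xi)$.

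(ii) For $a\in Z$, the ray from $\iota(a)$ to $\zeta$ begins with $\iota(a+s\xi)$. For two such points, the angles of the ideal triangle with third vertex $\zeta$ add up to $\pi$, so the triangle is flat \cite[II.9.3]{BH99}. These rays therefore extend $\iota|_Z$ to an isometric embedding of $Z+\R_{\ge0}\xi$. Now apply (B2).
\end{proof}

\subsection{Harmonic maps to buildings}
For a K\"ahler form $\omega$ write $\Box=\operatorname{tr}_\omega dd^c$. We use the following results of \cite[\S2]{KS93}, \cite{GS92} and \cite{Ser94}.

The equivariant Dirichlet problem with Lipschitz data over a smooth compact domain has a solution, continuous up to the boundary. If $u,u'$ are harmonic, then $d(u,u')$ and all Lipschitz convex functions of $u$ are subharmonic, and $\Box\,d^2(u,p)\ge c|du|^2$ with $c>0$. The Lipschitz constant of $u$ on a ball is at most a constant times the square root of its energy on a larger ball. Locally uniform limits of harmonic maps are harmonic.

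A point is \emph{regular} if $u$ maps a neighborhood of it into an apartment. The other points form a closed set of Hausdorff codimension at least two \cite[Theorem 6.4]{GS92}. The forms $\beta_u$ and $\la dd^cu\wedge dd^cu\ra$ are defined on the regular set $\mathcal R(u)$. For $n\geq2$, the Bochner formula holds across the singular set:
\begin{equation}\label{eq:bochner}
\int\beta_u\wedge dd^c\chi\wedge\omega^{n-2}=-\int_{\mathcal R(u)}\chi\,\la dd^cu\wedge dd^cu\ra\wedge\omega^{n-2}=c_n\int_{\mathcal R(u)}\chi\,|dd^cu|^2\omega^n
\end{equation}
for $\chi\in C^\infty_c(X)$, with $c_n>0$; see \cite[\S7]{GS92} and \cite[Appendix A]{BDDM}.

A locally Lipschitz map is \emph{pluriharmonic} if it is harmonic on every holomorphic disk. It is then harmonic for every K\"ahler metric, as shown in the proof of \cite[Theorem A]{BDDM}. The argument for the next lemma is also taken from that paper.

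\begin{lem}\label{lem:remove}
Let $u$ be locally Lipschitz. Suppose that, outside a closed set of Hausdorff codimension at least two, $u$ is locally of the form $\iota\circ F$ with $F$ pluriharmonic. Then $u$ is pluriharmonic.
\end{lem}

\begin{proof}
Almost every translate of a small disk meets the exceptional set in a set of length zero. On such a disk, consider the distance from $u$ to the harmonic map with the same boundary values. It is locally Lipschitz, and subharmonic off that set. It is thus subharmonic, hence zero. Pass to the limit over translates.
\end{proof}

\subsection{Exponents}
Given a good exponent, a root $\alpha$ is called \emph{wild} if $\alpha(\varphi)$ has a pole.

\begin{lem}\label{lem:exp}
\begin{enumerate}
\item If an exponent is $O(r)$ along all rays with $(\theta,z')$ in some non-empty open set, then $\varphi$ is holomorphic. In particular, an exponent bounded on a sector is trivial.
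\item Let $f$ be good. If $\alpha(f)$ is non-trivial and bounded above on a sector at $(x,\theta^0)$, then $\alpha(f)\to-\infty$ as $(z,\theta)\to(x,\theta^0)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Expand $\varphi=\sum\varphi_\kappa(z')e^{\kappa\cdot w}$. If $\varphi$ has a pole, choose $s$ with rationally independent entries such that $\kappa\cdot s>0$ for some non-zero term. One term then dominates, and gives exponential growth for generic $(\theta,z')$.

(ii) If $\alpha$ is not wild, then all $\alpha(\lambda_j)$ are non-positive and one is negative. Otherwise write $\alpha(\varphi)=e^{\kappa\cdot w}h(z)$ with $h(x)\neq0$. The real part of $h(x)e^{\sqrt{-1}\kappa\cdot\theta}$ is non-positive near $\theta^0$, hence negative at $\theta^0$. Letting one $t_j$ tend to infinity shows that $\alpha(\lambda_j)\le0$ whenever $\kappa_j=0$. The assertion follows.
\end{proof}

\begin{lem}\label{lem:piece}
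Let $f$ be a good exponent and $\iota$ a chart.
\begin{enumerate}
\item Suppose that $b_\zeta(\iota\circ f)-g$ is bounded on a sector, where $g$ is a real exponent. Then there are a unit vector $\xi$ and a chart $\iota'$ such that $\iota'_\infty(\xi)=\zeta$, the exponent $g+\la\xi,f\ra$ is trivial, and
\[
d(\iota(a),\iota'(a))\le C\bigl(1+|b_\zeta(\iota(a))+\la\xi,a\ra|\bigr)\qquad(a\in\fa).
\]
\item If $f_1$ is an exponent, $\iota_1$ is a chart, and $d(\iota\circ f,\iota_1\circ f_1)$ is bounded on a sector, then $f_1-\sigma f$ is trivial for some $\sigma\in W$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) There is an open set of $(\theta,z')$ such that, along all the corresponding rays, each wild $\alpha(f)$ tends to infinity with a fixed sign $\epsilon_\alpha$. Along these rays $f$ eventually lies in the convex set
\[
D=\{a:\epsilon_\alpha\alpha(a)>L\text{ for all wild }\alpha\}.
\]
For large $L$, the function $b_\zeta\circ\iota$ breaks in $D$ only along hyperplanes of non-wild roots. So the pieces $\ell$ occurring in $D$ differ by constants and combinations of non-wild roots, and the exponents $\ell\circ f-g$ have a common polar part. By Lemma \ref{lem:exp} this polar part vanishes. Thus $\ell\circ f-g=L_\ell(t)+O(1)$ with $L_\ell$ linear. The maximum of the finitely many $L_\ell$ vanishes on $\R_{>0}^l$, so one of them is zero.

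Let $-\xi$ be the gradient of this piece $\ell$, and let $Z$ be the interior of the polyhedron $\{b_\zeta\circ\iota=\ell\}$. Take $\iota'$ from Lemma \ref{lem:charts}(ii). The distance to a polyhedron is at most a constant times the largest violation of its defining inequalities. Hence $d(\iota(a),\iota'(a))\le2\operatorname{dist}(a,Z)\le C(b_\zeta(\iota(a))-\ell(a))$.

(ii) Apply (i) to $\zeta=(\iota_1)_\infty(\xi_1)$ and $g=-\la\xi_1,f_1\ra$, for each unit vector $\xi_1$. We find that $\fa$ is the union over $\sigma\in W$ of the subspaces $\{\xi_1:\la\xi_1,f_1-\sigma f\ra\text{ is trivial}\}$. One of them is $\fa$.
\end{proof}

By (ii) and the connectedness of $\R^l$, a Stokes map has a single exponent $f$ at $x$ that serves for all $\theta^0$. By (i), a fixed point $\zeta$ is compatible if and only if $b_\zeta\circ v$ differs from a real exponent by a bounded function on each small sector.

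\subsection{An auxiliary K\"ahler metric}
Let $T_j=-\log|s_j|\ge1$, where $s_j$ is the canonical section of $\mathcal O(\Sigma_j)$ with a smooth Hermitian norm. For a small $\ep>0$ put
\[
T=\sum_jT_j,\qquad \phi=\ep\sum_jT_j^{-1},\qquad\omega=\omega_0+dd^c\phi .
\]
We have $dd^cT_j^{-1}=2T_j^{-3}dT_j\wedge d^cT_j-T_j^{-2}dd^cT_j$. So $\omega\ge(1-C\ep)\omega_0$, and near a point of $\Sigma$ the metric $\omega$ is comparable to
\[
\sum_{j\le l}t_j^{-3}|dw_j|^2+|dz'|^2 .
\]
Unless stated otherwise, norms, volumes and $\Box$ refer to $\omega$. Smooth forms are bounded, $|dT|\le CT^{3/2}$, and $T^{3/2}$ is integrable. The smallest eigenvalue of $\omega_0$ with respect to $\omega$ tends to zero at $\Sigma$. For small $\ep$ this gives
\begin{equation}\label{eq:barrier}
\Box\phi=n-\operatorname{tr}_\omega\omega_0\ge\tfrac12\quad\text{near }\Sigma .
\end{equation}
This bounded barrier is our reason for using $\omega$ in place of a Poincar\'e-type metric.

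Fix a non-increasing smooth function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\chi_N=\chi(T/N)$. A $2$-form $\gamma$ is \emph{negligible} if $\int|\gamma\wedge dd^c\chi_N\wedge\omega^{n-2}|\to0$. A $1$-form has \emph{logarithmic size} if its coefficients in the coframe $dt_j,d\theta_j,dz',d\bar z'$ are bounded.

\begin{lem}\label{lem:metric}
\begin{enumerate}
\item Let $S$ be a closed positive $(n-1,n-1)$-current on $X$ with $\int S\wedge\omega_0<\infty$. Then $\int_{T\le2N}dT\wedge d^cT\wedge S=O(N)$, and $dd^c\chi_N\wedge S$ has total variation $O(1/N)$.
\item If $h$ is bounded and subharmonic on $U^*$, then $T\,\Box h$ has finite mass near each point of $U$.
\item A $2$-form $\gamma$ with $\int T|\gamma|<\infty$ is negligible. So is the product of a bounded $1$-form and a $1$-form of logarithmic size.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take a smooth convex function $\widetilde\chi$ vanishing on $[3,\infty)$, with $\widetilde\chi''\ge1$ on $[0,2]$. Expanding $\int dd^c\widetilde\chi(T/N)\wedge S=0$ gives the first bound. The second follows from
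\begin{equation}\label{eq:cut}
dd^c\chi_N=N^{-2}\chi''\,dT\wedge d^cT+N^{-1}\chi'\,dd^cT .
\end{equation}

(ii) For $0\le\psi\in C_c^\infty(U)$ we have $|\Box(\psi T\chi_N)|\le C(T^{3/2}+N^{-1}|dT|^2\mathbf 1_{T\le2N})$. By (i) this is bounded in $L^1$. So $\int\psi T\chi_N\Box h=\int h\,\Box(\psi T\chi_N)$ is bounded.

(iii) The first claim holds because $|dd^c\chi_N|\le CT\mathbf 1_{T\ge N}$. Let $\nu$ have logarithmic size. Then $|\nu|\le CT^{3/2}$ is integrable, which handles the last term of \eqref{eq:cut}. Also $|dT\wedge d^cT\wedge\nu|$ is bounded by a sum of terms $C\prod t_j^{3k_j/2}$ with $k_j\le2$ and $\sum k_j\le3$. At most one $k_j$ equals $2$, so the integral over $\{T\le2N\}$ is $O(N)$.
\end{proof}

\section{Existence of harmonic maps with prescribed asymptotics}

From now on, until the end of \S\ref{sec:proofA}, $v$ is a Stokes map. This section proves the following alternative.

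\begin{thm}\label{thm:exist}
Either there is an equivariant $\omega$-harmonic map at bounded distance from $v$, or $\Gamma$ fixes a point $\zeta\in\partial\Delta$ with $\mu(\zeta)\le0$.
\end{thm}

\subsection{Local models}\label{sec:models}
Let $f$ be the exponent of $v$ at $x\in\Sigma$. Let $V$ be the intersection of the kernels of the roots $\alpha$ for which $\alpha(f)$ is trivial. After adding a trivial exponent, we may assume that $f$ takes values in $V$. Every sector contains a ray along which $|\alpha(f)|\to\infty$ for all the other roots. By Lemma \ref{lem:charts}(i), all charts adapted on that sector agree at infinity on some face $\tau$ spanning $V$.

\begin{prop}\label{prop:model}
There are a linear map $c:\R^l\to\fa$ and a constant $C_0$ with the following property. Put $F=f+c(\theta)$. For every $r>0$ there are a polydisk $U$ centered at $x$ and a map $J:\widetilde{U^*}\times B_r\to\Delta$ such that:
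\begin{enumerate}
\item each point of $\R^l$ has a neighborhood such that, for $\theta$ in it, $J(z,a)=\iota(F(z)+a)$ with a single chart $\iota$;
\item $J$ is equivariant under a subgroup of finite index of $\pi_1(U^*)$;
\item the pluriharmonic map $m=J(\cdot,0)$ satisfies $d(m,v)\le C_0$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1:} \emph{Comparison of adapted charts.}
Let $\iota,\iota'$ be adapted on a sector $S$ at $(x,\theta^0)$, and let $P,P'$ be the parallel sets of $\iota(V),\iota'(V)$. We claim that there is an isomorphism $p\mapsto p'$ from $P$ to $P'$ such that
\begin{equation}\label{eq:glue}
p+f(z)=p'+f(z)
\end{equation}
on a smaller sector, which can be chosen uniformly for $p$ in a bounded set.

If all roots vanish on $V$, then $P=P'=\Delta$ and we take $p'=p$. Otherwise, take a unit vector $\xi\in\tau$ and let $p'$ be the retraction of $p$ onto $P'$ from $\iota_\infty(\xi)$. By Lemma \ref{lem:entry}, $p+s\xi=p'+s\xi$ for one value of $s$ and all $p$ in the bounded set. By (B1), the set $\{a\in V:p+a=p'+a\}$ is cut out by inequalities $\alpha\le c_\alpha$, where $\alpha|_V\ne0$ and $c_\alpha\ge\alpha(s\xi)$.

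Suppose that $\alpha(f)$ is unbounded above on $S$ for one of these roots. The two sides of \eqref{eq:glue} are at bounded distance on $S$. So Lemma \ref{lem:charts}(i), applied to a suitable sequence, gives a face $\tau'\subset V$ on which $\alpha>0$ and along which the two flats are asymptotic. They then coincide on $s\xi+\tau'$, a contradiction. Hence $\alpha(f)\to-\infty$ by Lemma \ref{lem:exp}(ii), and \eqref{eq:glue} follows.

\smallskip
\textbf{Step 2:} \emph{A building of germs.}
By Step 1, the set of germs at $(x,\theta^0)$ of the maps $z\mapsto p+f(z)$ is a building which does not depend on the adapted chart. Since \eqref{eq:glue} determines $p'$, these buildings form a locally constant sheaf on $\R^l$. Let $\cP$ be the building of its global sections.

Given a compact set of values of $\theta$ and a bounded subset of $\cP$, Step 1 and compactness show that evaluation $\ev_z$ is well defined on that subset for $z$ close to $x$. It is an isometric embedding into $\Delta$. The lattice $\Lambda=(2\pi q\Z)^l$ preserves $f$. It therefore acts on $\cP$ by automorphisms, with
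\[
\ev_{\gamma z}(\gamma p)=\varrho(\gamma)\ev_z(p).
\]

\smallskip
\textbf{Step 3:} \emph{Construction of $J$.}
Commuting semisimple isometries act by translations on some flat, by repeated use of \cite[II.6.2, II.6.8, II.6.9]{BH99}. By (B5) and (B2), there are therefore a chart $\jmath$ of $\cP$ and a linear map $c$ with $\gamma\jmath(c(\theta))=\jmath(c(\theta+\gamma))$ for $\gamma\in\Lambda$.

The charts $\gamma\jmath(\,\cdot-c(\gamma))$ all agree on $c(\R^l)$. By local finiteness they have finitely many restrictions to $B_r$. Two of them which agree on $B_r$ agree on $c(\R^l)+B_r$, since their coincidence set is closed and convex. Hence
\[
J(z,a)=\ev_z\bigl(\jmath(c(\theta)+a)\bigr)
\]
is equivariant under a subgroup of finite index. It is defined over a compact fundamental domain for $z$ near $x$, and then on all of $\widetilde{U^*}$. Property (i) holds by construction. The map $m$ is $\Lambda$-equivariant and its germ is independent of $r$, which gives (iii).
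\end{proof}

We call $(F,J)$ a \emph{local model of radius $r$}. It has finitely many branches over $U^*$, up to adding constants to $F$.

Cover $\oX$ by finitely many polydisks carrying local models and finitely many balls relatively compact in $X$. On each ball take a constant map as $m$. We obtain finitely many local pluriharmonic maps $m_i$, counting all branches, at bounded distance from $v$. Taking centers of mass with a partition of unity \cite[\S2.5]{KS93}, we may assume that $v$ is locally Lipschitz.

Choose cut-off functions $\rho_i:\oX\to[0,1]$, compactly supported in these open sets, with $\max_i\rho_i=1$. If local functions $h_i$ differ from one another by less than $A$, then
\begin{equation}\label{eq:max}
h=\max_i(h_i+A\rho_i)
\end{equation}
is a global function, and the $i$-th term plays no role near the boundary of its domain. If the $h_i$ are plurisubharmonic, then $dd^ch\ge-C\omega_0$. If they are subharmonic, then $\Box h\ge-C$. The constant depends on the $h_i$ only through $A$. This is the usual gluing by maxima of pluripotential theory.

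\subsection{Slopes}\label{sec:slopes}
Let $\zeta$ be fixed by $\Gamma$, so that $\Gamma$ changes $b_\zeta$ by constants. Applying \eqref{eq:max} to $h_i=b_\zeta\circ m_i$ gives a function $g$ as in the introduction. Two choices of $g$ differ by a bounded function on $X$. By Lemma \ref{lem:metric}(i), they give the same slope.

\begin{lem}\label{lem:slope}
Suppose that $\mu(\zeta)<\infty$.
\begin{enumerate}
\item Near $x\in\Sigma$ we have $g=h+g_x+\sum c_j\theta_j$. Here $h$ is quasi-plurisubharmonic on $U$, the current $dd^ch$ does not charge $\Sigma$, the $c_j$ are real constants, and $g_x$ is a real exponent.
\item Let $\mu_j$ be the weights of the $g_x$, and put $D=\sum\mu_j\Sigma_j$. The extension of $dd^cg$ by zero has class $2\pi[D]$. In particular $\mu(\zeta)=2\pi D\cdot[\omega_0]^{n-1}$.
\item If $\Sigma$ is smooth, then $\zeta$ is compatible.
\end{enumerate}
Moreover, a compatible fixed point has finite slope, and its functions $h$ are bounded. If in addition $[D]=0$, then $g$ can be chosen pluriharmonic.
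\end{lem}

\begin{proof}
(i) By the Skoda--El Mir theorem \cite[III.2.3]{Dem}, the extension of $dd^cg$ by zero is closed. Let $h$ be a local potential. Then $g-h$ is pluriharmonic with constant periods, so it equals $\re\varphi+\sum(\mu_jt_j+c_j\theta_j)$ with $\varphi$ holomorphic on $U^*$. Since $h$ is bounded above, $\re\varphi\ge-Ce^{CT}$. This bound on one side controls the Fourier coefficients in $\theta$, and shows that $\varphi$ is meromorphic.

(ii) The local functions $g-h$ differ by smooth functions, and so do the functions $\im\varphi-\sum c_jt_j$. Patch them by a partition of unity to functions $g_0$ and $H$. Then $dd^cg_0$ extends to a smooth form in the class of our current, and $d^cg_0-dH-\sum\mu_jd^cT_j$ is smooth on $\oX$. The smooth form $dd^cT_j$ has class $2\pi[\Sigma_j]$.

(iii) On a sector, $h=\max_\ell(\ell\circ f-g_x)+O(1)$, where $\ell$ runs over the pieces of $b_\zeta\circ\iota$. Each exponent $\ell\circ f-g_x$ is bounded above. If none is trivial, then $\limsup h/t_1<0$ along almost every ray, because $l=1$. By Fatou's lemma $h$ would have positive generic Lelong number along $\Sigma$, contrary to (i). So $h$ is bounded, and $\zeta$ is compatible.

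Finally, let $\zeta$ be compatible. The exponents describing $g$ on the sectors at $x$ agree up to trivial exponents. We can therefore choose one of them, $g_x$, to be single-valued on $U^*$. For suitable $c_j$, the function $h=g-g_x-\sum c_j\theta_j$ is single-valued, bounded and quasi-plurisubharmonic. It extends to $U$, so the slope is finite. The function $g-g_0$ is now bounded. If $[D]=0$, the $dd^c$-lemma gives a smooth function on $\oX$ whose sum with $g_0$ is pluriharmonic.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exist}}
\textbf{Step 1:} \emph{An estimate up to the boundary.}
For large $N$, let $u_N$ be the equivariant harmonic map over $\{T\le N\}$ with boundary values $v$. Apply \eqref{eq:max} to $h_i=d(u_N,m_i)$. We get a function $h=d(u_N,v)+O(1)$ with $\Box h\ge-C$, uniformly in $N$. By \eqref{eq:barrier}, $h+2C\phi$ is subharmonic outside a fixed compact set $E\subset X$. The maximum principle gives
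\begin{equation}\label{eq:sup}
d(u_N,v)\le M_N+C,\qquad M_N=\max_Ed(u_N,v).
\end{equation}
If a subsequence of $M_N$ is bounded, a further subsequence of $u_N$ converges to the required harmonic map. Assume from now on that $M_N\to\infty$.

\smallskip
\textbf{Step 2:} \emph{A fixed point at infinity.}
Fix $o\in\Delta$. The subharmonic functions $s_N=d(u_N,o)-M_N$ are locally uniformly bounded above on $\tX$. Each is at least $-C$ somewhere in a fixed compact set. A subsequence therefore converges, in $L^1_{\rm loc}$ and almost everywhere, to a subharmonic function $s$.

The functions $d^2(u_N,o)-M_N^2=s_N(s_N+2M_N)$ are $O(M_N)$ in $L^1_{\rm loc}$. So the local energies of $u_N$ are $O(M_N)$, and the local Lipschitz constants are $O(\sqrt{M_N})$. After passing to a subsequence, $u_N(z)$ converges to a point $\zeta\in\partial\Delta$ independent of $z$. By equivariance, $\Gamma$ fixes $\zeta$. With the normalization $b_\zeta(o)=0$, we have
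\[
d(u_N,v)-M_N\longrightarrow s+b_\zeta\circ v\quad\text{almost everywhere}.
\]
By \eqref{eq:sup}, $s+g$ descends to a function on $X$ which is bounded above.

\smallskip
\textbf{Step 3:} \emph{Its slope.}
We have $\Box(s+g)\ge\Box g\ge-C$. The bounded function $h_L=\max(s+g,-L)$ also satisfies $\Box h_L\geq-C$, and $\int_X\Box h_L=0$ by Lemma \ref{lem:metric}(i). Let $L\to\infty$. Lower semicontinuity of mass gives $\int_X\Box(s+g)\le0$, and hence $\int_Xdd^cg\wedge\omega^{n-1}\le0$.

It remains to replace $\omega$ by $\omega_0$. Let $S$ be a closed positive $(1,1)$-current on $X$ with $\int S\wedge\omega^{n-1}<\infty$. By Lemma \ref{lem:metric}(i),
\[
\int\chi_NS\wedge(\omega^{n-1}-\omega_0^{n-1})=\sum_{k=0}^{n-2}\int\phi\,dd^c\chi_N\wedge S\wedge\omega^k\wedge\omega_0^{n-2-k}\longrightarrow0 .
\]
Applying this to $dd^cg+C\omega_0$ and to $\omega_0$ gives $\mu(\zeta)\le0$. \qed

\section{Energy estimate and the Bochner identity}

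\begin{thm}\label{thm:identity}
Let $n\ge2$, and let $u$ be an equivariant $\omega$-harmonic map at bounded distance from $v$. Then
\[
c_n\int_{\mathcal R(u)}|dd^cu|^2\omega^n=-4\pi^2Q(v).
\]
In particular $Q(v)\le0$, with equality if and only if $u$ is pluriharmonic.
\end{thm}

The last assertion follows from the identity and Lemma \ref{lem:remove}.

\subsection{Local energy estimate at infinity}
Take a local model $(F,J)$ at $x\in\Sigma$ whose radius is at least $3$ and large compared with $C_0+\sup d(u,v)$. For a chamber $\fc$ put
\[
e_\fc=r_{\iota,\fc}\circ u-F,
\]
with $\iota$ as in Proposition \ref{prop:model}(i). By Lemma \ref{lem:retr}(ii) this is independent of $\iota$. It is a bounded, locally Lipschitz function on a finite cover of $U^*$.

\begin{lem}\label{lem:energy}
We have $\beta_u=\beta_{F+e_\fc}$ almost everywhere. The function $\delta=\sum_\fc|de_\fc|$ satisfies $\int T\delta^2<\infty$ near each point of $U$. For any two chambers,
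\[
|\la e_\fc-e_{\fc'},d^cF\ra|\le C\delta\quad\text{almost everywhere}.
\]
\end{lem}

\begin{proof}
The first claim follows from Lemma \ref{lem:retr}(i). By the same lemma, $h=C-\la\xi,e_\fc\ra$ is subharmonic for $\xi\in\fc$, and it is positive for large $C$. Since $\Box h^2\ge c|dh|^2$, Lemma \ref{lem:metric}(ii), applied to the sum of the branches of $h^2$, gives the second claim.

For the third, we may assume that the chambers are adjacent along $\ker\alpha$. Where $e_\fc\ne e_{\fc'}$, Lemma \ref{lem:retr}(iii) gives $2\alpha(dF)=-\alpha(de_\fc+de_{\fc'})$. Also $e_\fc-e_{\fc'}$ is bounded and orthogonal to $\ker\alpha$.
\end{proof}

\subsection{Comparison of local models}
Let $(F_i,J_i)$ be finitely many branches of local models of radius at least $3$, all defined near $y\in\Sigma$. Put $m_i=J_i(\cdot,0)$. Let $f$, $V$, $\cP$ and $\theta\in\R^l$ now refer to the point $y$. We are free to replace $(F_i,J_i)$ by $(\sigma_iF_i+a_i,J_i(\cdot,\sigma_i^{-1}\cdot))$, with $\sigma_i\in W$ and $a_i\in\fa$.

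\begin{lem}\label{lem:compare}
After such replacements, the following hold near $y$.
\begin{enumerate}
\item $F_i-f-c(\theta)$ is smooth, for a linear map $c$ independent of $i$.
\item Put $\fb=V+c(\R^l)$. For $a\in\fb\cap B_1$ and all $i,k$,
\[
d^2(J_i(z,a),m_k(z))-d^2(m_i(z),m_k(z))=|a|^2+2\la a,F_i(z)-F_k(z)\ra .
\]
\item On a small sector write $J_i(z,a)=\iota_i(F_i(z)+a)$. There is a chamber $\fc$ for which $\pr_V\circ\, r_{\iota_i,\fc}$ is independent of $i$.
\end{enumerate}
Up to a common element of $W\rtimes\fa$, two normalizations satisfying \textup{(i)} and \textup{(ii)} differ by pairs $(\sigma_i,a_i)$ such that $\sigma_i$ fixes $\fb$ pointwise and $a_i\perp\fb$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:piece}(ii) we may assume that $F_i=f+c^i(\theta)+h_i$, with $c^i$ linear and $h_i$ smooth and zero at $y$. On a small sector the chart $\iota_i$ is adapted. It defines a chart $\jmath$ of $\cP$ with
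\[
J_i(z,a)=\ev_z\bigl(\jmath(c^i(\theta)+h_i(z)+a)\bigr).
\]
Since $\ev_z$ is injective, the charts $\jmath$ from overlapping sectors agree on $c^i(\theta)+B_2$. So $(\theta,a)\mapsto\jmath(c^i(\theta)+a)$ is well defined on $\R^l\times B_2$. It sends segments to local geodesics, which are geodesics. It is therefore induced by an isometric embedding of $c^i(\R^l)+B_2$. By (B2), we may use a single chart $\jmath_i$ on all sectors.

The maps $\jmath_i\circ c^i$ are equivariant under a common lattice, so they parametrize parallel flats at bounded distance. Any two lie in an apartment of $\cP$, by (B2). Hence the $c^i$ are conjugate under the Weyl group of $\cP$, which fixes $f$. This gives (i).

The parametrized flats $\jmath_i|_\fb$ are now parallel. Their parallel set splits as $\fb\times Y$ \cite[II.2.14]{BH99} and contains each $\jmath_i(\fa)$. Add constants to the $F_i$, and translate the $\jmath_i$ accordingly, so that the $\fb$-coordinate of $\jmath_i(a)$ is $\pr_\fb a$. Then (ii) holds, because $\ev_z$ is isometric.

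For (iii), the charts $\iota_i$ agree at infinity on a face $\tau$ spanning $V$. Choose $\fc$ with $\tau\subset\overline\fc$. By Lemma \ref{lem:retr}(i), the maps $\pr_V\circ\, r_{\iota_i,\fc}$ differ by constants. By \eqref{eq:glue}, $m_k(z)$ lies in the parallel set of $\iota_i(V)$, on which $\pr_V\circ\, r_{\iota_i,\fc}$ is the $V$-coordinate. By (ii), this coordinate of $m_k(z)$ is $\pr_VF_k(z)$ for every $i$. So the constants vanish.

Finally, make two normalizations agree for one index. For any other index they differ by a pair $(\sigma,a)$ with $\sigma f-f$ trivial and $\sigma c=c$. The fixed space of $\sigma$ is an intersection of root hyperplanes, and $\alpha(f)$ is trivial for each of these roots. So $\sigma$ fixes $V$, and hence $\fb$. Property (ii) then forces $a\perp\fb$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:identity}}
Put $\Omega_N=dd^c\chi_N\wedge\omega^{n-2}$. By \eqref{eq:bochner}, we must compute $I=\lim_N\int\beta_u\wedge\Omega_N$. We write $\gamma\equiv\gamma'$ if $\gamma-\gamma'$ is negligible. Forms of type $(2,0)$ and $(0,2)$ are negligible.

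Cover $\Sigma$ by finitely many models as in Lemma \ref{lem:energy}, and take a subordinate partition of unity near $\Sigma$. Share each of its functions equally among the branches of the corresponding model. Locally we then have branches $(F_i,J_i)$ and smooth functions $\psi_i$ with $\sum\psi_i=1$. Let $e_i$ be the function $e_\fc$ of the $i$-th branch, for one chamber fixed for each model. Let $\delta$ now be the sum of the functions $\delta$ of all the branches.

\smallskip
\textbf{Step 1:} \emph{Integration by parts.}
Put $\nu_i=\la e_i,d^cF_i\ra$. Since $dd^cF_i=0$, Lemmas \ref{lem:energy} and \ref{lem:metric}(iii) give $\beta_u\equiv\beta_{F_i}+2d\nu_i$. Multiply by $\psi_i$ and integrate by parts on the finite covers. As $\Omega_N$ is closed, we obtain
\[
I=\lim_N\int\gamma\wedge\Omega_N,\qquad\gamma=\sum_i\psi_i\beta_{F_i}-2\sum_id\psi_i\wedge\nu_i .
\]

\smallskip
\textbf{Step 2:} \emph{Elimination of $u$.}
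Near $y\in\Sigma$, normalize the branches as in Lemma \ref{lem:compare}, and set
\[
G=\sum_i\psi_i\pr_\fb F_i,\qquad\eta=\sum_i(\pr_\fb F_i)\,d\psi_i .
\]
The form $\eta$ is smooth, because $\sum d\psi_i=0$ and the $F_i$ differ by smooth functions. The components of $F_i$ orthogonal to $\fb$ are smooth. The forms $\pr_\fb dF_i-dG$ are smooth, and their average with weights $\psi_i$ is $-\eta$. Therefore
\[
\sum_i\psi_i\beta_{F_i}\equiv\beta_G-2\la\eta\wedge d^cG\ra .
\]
On a small sector take the chamber $\fc$ of Lemma \ref{lem:compare}(iii). By Lemma \ref{lem:energy},
\[
\nu_i=\la r_{\iota_i,\fc}\circ u-F_i,\,d^cf\ra+O(\delta)+(\text{a form of logarithmic size}).
\]
The two error terms become negligible after multiplication by $d\psi_i$, by Lemma \ref{lem:metric}(iii). Since $f$ takes values in $V$, the term containing $u$ is independent of $i$, and it cancels in the sum. Also $d^cG-d^cf$ has logarithmic size. Hence
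\[
\sum_id\psi_i\wedge\nu_i\equiv-\la\eta\wedge d^cf\ra\equiv-\la\eta\wedge d^cG\ra .
\]
Finitely many sectors cover a neighborhood of $y$ in $X$, so $\gamma\equiv\beta_G$ near $y$.

\smallskip
\textbf{Step 3:} \emph{Elimination of the polar parts and of the monodromy.}
In the coordinates of its own model, write
\[
F_i=\re\varphi+\sum(\lambda_jt_j+c_j\theta_j),\qquad H_i=\im\varphi-\sum c_jt_j .
\]
Thus $d^cF_i-dH_i=\sum\lambda_jd\theta_j$. When $F_i$ is replaced by $\sigma_iF_i+a_i$, we replace $H_i$ by $\sigma_iH_i$. After the normalization at $y$, the $H_i$ differ by smooth functions. Put $H=\sum\psi_i\pr_\fb H_i$. Then
\begin{equation}\label{eq:A}
A:=d^cG-dH=\sum_{\Sigma_j\ni y}\lambda_j\,d^cT_j+(\text{a smooth form}).
\end{equation}
In particular $dA=dd^cG$ is smooth, and
\begin{equation}\label{eq:CS}
d^c\beta_G+d\la H,dA\ra=-\la dA\wedge A\ra .
\end{equation}

By the last assertion of Lemma \ref{lem:compare}, the triple $(dG,H,A)$ is canonical up to a linear isometry. So the scalar forms in \eqref{eq:CS} are single-valued near $y$. For $y'\in\Sigma$ close to $y$, a normalization at $y$ is also one at $y'$, with a subspace $\fb'\subset\fb$. The triple at $y'$ is the projection to $\fb'$ of the triple at $y$, and the complementary components are smooth at $y'$.

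A partition of unity therefore gives a $(1,1)$-form $B$ and a $2$-form $\Xi$ on $X$ such that $B-\beta_G$ and $\Xi-\la H,dA\ra$ are smooth at every $y\in\Sigma$. In the same way, the forms $A_j=\la\lambda_j,A\ra$ glue exactly on a neighborhood of $\Sigma_j$, since $\lambda_j\in\fb'$ for $y'\in\Sigma_j$. Put $\Psi=d^cB+d\Xi$. By \eqref{eq:A} and \eqref{eq:CS},
\begin{equation}\label{eq:Psi}
\Psi=-\sum_{\Sigma_j\ni y}dA_j\wedge d^cT_j+(\text{a smooth form}),
\end{equation}
and $d\Psi=dd^cB$ is smooth along $\Sigma$.

\smallskip
\textbf{Step 4:} \emph{Residues.}
By Step 2,
\[
I=\lim_N\int B\wedge\Omega_N=\int_Xd\Psi\wedge\omega^{n-2}=\int_Xd\Psi\wedge\omega_0^{n-2}.
\]
For the last equality, insert $\chi_N$, move $dd^c$ from $\phi$ to $\chi_N$, and use Lemma \ref{lem:metric}(i). Stokes' formula holds for forms which are smooth in the variables $z_j^{1/q}$. Applied to \eqref{eq:Psi}, it gives
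\[
I=-2\pi\sum_j\int_{\Sigma_j}dA_j\wedge\omega_0^{n-2}.
\]
By \eqref{eq:A}, the form $A_j-|\lambda_j|^2d^cT_j$ restricts to $\Sigma_j$. Locally, the restriction is $\sum_{k\ne j}\la\lambda_j,\lambda_k\ra d^cT_k$ plus a smooth form. Stokes' formula on $\Sigma_j$ gives
\[
\frac1{2\pi}\int_{\Sigma_j}dA_j\wedge\omega_0^{n-2}=|\lambda_j|^2\,\Sigma_j^2\cdot[\omega_0]^{n-2}+\sum_{k\ne j}\int_{\Sigma_j\cap\Sigma_k}\la\lambda_j,\lambda_k\ra\,\omega_0^{n-2}.
\]
Hence $I=-4\pi^2Q(v)$. \qed

\section{Proof of Theorem \ref{A}}\label{sec:proofA}

\subsection{Necessity and uniqueness}
Let $u$ be an equivariant pluriharmonic map at bounded distance from $v$. It is $\omega$-harmonic, so $Q(v)=0$ by Theorem \ref{thm:identity}. For a fixed point $\zeta$, we may take the plurisubharmonic function $g=b_\zeta\circ u$. Thus $\mu(\zeta)\ge0$. If $\mu(\zeta)=0$, then $dd^cg=0$ and we can take $h=0$ in Lemma \ref{lem:slope}(i). So $\zeta$ is compatible, and $v$ is semistable.

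If $u'$ is another such map, then $d(u,u')$ is bounded and plurisubharmonic on $X$, hence constant. By local finiteness, each point of a dense open set has a neighborhood on which each of $u,u'$ takes values in one closed cell. In an apartment containing both cells, $u-u'$ is pluriharmonic of constant norm, so it is constant. This proves (iii).

\subsection{The inequality and existence}
Let $v$ be semistable. We prove by induction on $\dim\Delta$ that $Q(v)\le0$, and that $u$ exists if $Q(v)=0$. The case of a point is trivial. In the first case of Theorem \ref{thm:exist}, Theorem \ref{thm:identity} gives both assertions; for $n=1$, harmonic maps are already pluriharmonic. In the second case there is a compatible fixed point $\zeta$ with $\mu(\zeta)=0$.

\smallskip
\textbf{Step 1:} \emph{Passing to a smaller building.}
Let $R$ be the retraction onto the parallel set $P=\R\times\Delta'$ of a line ending at $\zeta$. Write $R=(-b_\zeta,R')$. The fibers of $R$ are permuted by $\Gamma$, so $\Gamma$ acts on $P$ with $R$ equivariant. It acts by translations on $\R$ and by automorphisms on $\Delta'$.

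Fix a unit vector $\xi$ of the type of $\zeta$. By compatibility, we can choose the adapted charts and their exponents so that $\iota_\infty(\xi)=\zeta$. Then $R\circ\iota$ is a chart of $P$. So $v'=R'\circ v$ is a Stokes map into $\Delta'$ with exponents $\pr_{\xi^\perp}f$. The divisor $D$ of Lemma \ref{lem:slope} has coefficients $\mu_j=-\la\xi,\lambda_j\ra$. Therefore, for $n\ge2$,
\begin{equation}\label{eq:split}
Q(v)=Q(v')+D^2\cdot[\omega_0]^{n-2}.
\end{equation}

\smallskip
\textbf{Step 2:} \emph{The map $v'$ is semistable.}
Let $\zeta'\in\partial\Delta'$ be fixed. Let $\zeta_\ep\in\partial P$ be the point at a small angle $\ep>0$ from $\zeta$ towards $\zeta'$. It lies in a closed chamber with $\zeta$. By \eqref{eq:bR},
\[
b_{\zeta_\ep}=\cos\ep\cdot b_\zeta+\sin\ep\cdot b_{\zeta'}\circ R' .
\]
So $\zeta_\ep$ is fixed by $\Gamma$, and $\mu(\zeta_\ep)=\sin\ep\cdot\mu(\zeta')$. Hence $\mu(\zeta')\ge0$. If equality holds, then $\zeta_\ep$ is compatible. Then $b_{\zeta'}\circ v'$ differs from a real exponent by a bounded function on small sectors, and $\zeta'$ is compatible.

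By induction $Q(v')\le0$. Since $D\cdot[\omega_0]^{n-1}=0$, the Hodge index theorem shows that the last term of \eqref{eq:split} is non-positive, and zero only if $[D]=0$. Thus $Q(v)\le0$.

Suppose now that $Q(v)=0$. Then $Q(v')=0$ and $[D]=0$; for $n=1$ both are immediate. The induction hypothesis and Lemma \ref{lem:slope} give an equivariant pluriharmonic map $\hat u:\tX\to P$ at bounded distance from $R\circ v$.

\smallskip
\textbf{Step 3:} \emph{Lifting to $\Delta$.}
Cover $X$ by finitely many sectors and relatively compact balls, and let $S_i\subset\tX$ be all their lifts. We can choose, equivariantly, parallel sets $P_i$ of lines ending at $\zeta$ such that $d(v,P_i)\le C$ on $S_i$. Put $u_i=(R|_{P_i})^{-1}\circ\hat u$ on $S_i$. These maps are pluriharmonic and at uniformly bounded distance from $v$.

By Lemma \ref{lem:entry} there is one $L>0$ such that $u_i+L\xi$ takes values in $P_k$ on $S_i\cap S_k$, for all $i,k$. There it has the same image under $R$ as $u_k+L\xi$, so the two maps are equal. The maps $u_i+L\xi$ therefore glue to an equivariant pluriharmonic map at bounded distance from $v$. \qed

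\section{Pluriharmonic maps of polynomial growth}\label{sec:converse}

\subsection{Existence of adapted charts}
Let $u$ be pluriharmonic on a connected manifold, and let $F$ be a pluriharmonic $\fa$-valued function. We say that $u$ has \emph{primitive} $F$ if $u=\iota\circ F$ on some non-empty open set, for a chart $\iota$. The regular set is connected. By (B1) and analytic continuation, $u$ then has this form near every regular point.

\begin{prop}\label{prop:converse}
Let $f$ be a good exponent with $q=1$, such that the polar divisors of the functions $\alpha(\varphi)$ are totally ordered. Let $u$ be a pluriharmonic map on a sector at $(x,\theta^0)$ with primitive $F=f+\sum c_j\theta_j$. Then $d(u,\iota\circ f)$ is bounded on a smaller sector at $(x,\theta^0)$, for some chart $\iota$.
\end{prop}

\begin{proof}
We argue by induction on $l$, for all buildings at once. The case $l=0$ is trivial. We say that $\iota$ is adapted to $u$ on a set if $d(u,\iota\circ F)$ is bounded there.

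By the ordering hypothesis, we may assume that every wild $\alpha(\varphi)$ has a pole along $z_1=0$, of order $\kappa_1\in[1,k]$ for some $k\ge1$. Call a root \emph{inactive} if it is not wild and $\alpha(\lambda_1)=0$. Let $V_1$ be the intersection of the kernels of the inactive roots. Along a path on which only $w_1$ varies,
\begin{equation}\label{eq:drift}
|\dot F-\pr_{V_1}\dot F|\le C\bigl(e^{-t_1}|\dot t_1|+|\dot\theta_1|\bigr).
\end{equation}
A \emph{slice} is a level set of $w_1$ through a regular point. The induction hypothesis applies to the restriction of $u$ to a slice.

Suppose first that all roots are inactive. Then $V_1$ is a Euclidean factor of $\Delta$, and the $V_1$-components of $u$ and $F$ differ by a constant. By \eqref{eq:drift}, the other components move a bounded distance as $w_1$ varies in its half-strip. So a chart adapted on a sector of a slice is adapted on a sector. We assume from now on that some root is active.

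\smallskip
\textbf{Step 1:} \emph{Monotone paths.}
Put $\vartheta=\theta_1-\theta_1^0$. Choose $0<\ep'\ll\ep\ll1$, and let
\[
S=\{|\vartheta|<\ep,\ |\theta_j-\theta_j^0|<\ep'\ (j\ge2),\ t_j>1/\ep'\ (j\ge1),\ |z'|<\ep'\}.
\]
For wild $\alpha$, the derivative of $\alpha(F)$ in the direction of argument $\psi$ in the $w_1$-plane has the sign of $\cos(\gamma_\alpha+\kappa_1\vartheta+\psi+o(1))$. Here $\gamma_\alpha$ is a constant and $o(1)\to0$ as $\ep'\to0$. For the other active roots and small $\psi$, it has the sign of $\alpha(\lambda_1)$. We take $\ep$ so small that $\cos(\gamma_\alpha+s)\ne0$ for $0<|s|\le4k\ep$.

Each active $\alpha(\dot F)$ then has one and the same sign along all the following paths in the variable $w_1$:
\begin{itemize}
\item segments in $S$ with $\psi=2k\ep$;
\item horizontal half-lines, that is $\psi=0$, with $\ep/4<\vartheta<\ep$.
\end{itemize}
These signs define a face $\tau_+$ spanning $V_1$. Reversing the signs of $\psi$ and $\vartheta$ gives a face $\tau_-$.

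Let $\tau$ be one of these two faces, and let $\xi\in\tau$ be a unit vector. Call a piecewise linear path \emph{monotone} if $\alpha(\dot F)>0$ for every root positive on $\tau$. Then $\dot F-s\xi$ lies in a closed chamber with $\xi$ for small $s>0$. Hence
\begin{equation}\label{eq:mono}
\la\xi-\sigma\xi,\dot F\ra>0\quad\text{whenever }\sigma\in W,\ \sigma\xi\ne\xi .
\end{equation}
Averaging $\dot F$ over the stabilizer of $\xi$ shows also that $\pr_{V_1}\dot F\in\tau$.

In the region covered by the horizontal half-lines, all first derivatives of an active $\alpha(F)$ are bounded by a constant times $|\partial\alpha(F)/\partial t_1|$. So segments there which are nearly parallel to the $t_1$-axis are monotone. It follows that every point of $S$ is joined by a monotone path to any given one of these half-lines.

\smallskip
\textbf{Step 2:} \emph{There is a point $\zeta$ of type $W\xi$ such that $h=b_\zeta\circ u+\la\xi,F\ra$ is constant on $S$.}
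First let $\zeta$ be any point of this type. Consider a monotone path in the regular set, and write $u=\iota\circ F$ near one of its points $z$. The right derivative of $h$ along the path is the maximum of $\la\xi-\sigma\xi,\dot F\ra$, where $-\sigma\xi$ runs over the gradients of the pieces attaining $b_\zeta\circ\iota$ at $F(z)$. If this derivative vanishes, \eqref{eq:mono} shows that
\begin{equation}\label{eq:active}
b_\zeta\circ\iota+\la\xi,\cdot\ra\quad\text{is constant near }F(z).
\end{equation}
In particular $h$ is constant near $z$. So if $h$ is constant on a final arc of the path, it is constant along the whole path.

Almost every small translate of a path avoids the singular set. By continuity, if any monotone path ends at a point near which $h$ is constant, then $h$ is constant on a neighborhood of the path.

Now take one of the horizontal half-lines, contained in the regular set. Let $\iota^s$ be a local chart for $u$ at time $s$. For $\zeta=\iota^s_\infty(\xi)$, the function $h$ is constant on the half-line up to time $s$. Let $\zeta$ be a limit point of these points as $s\to\infty$. Then $h$ is constant on the whole half-line, and by \eqref{eq:active} on a neighborhood of it. By Step 1, $h$ is constant on $S$.

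Thus \eqref{eq:active} holds at every regular point. By Lemma \ref{lem:charts}(ii), the local charts with $u=\iota\circ F$ can all be chosen with $\iota_\infty(\xi)=\zeta$. Let $R:\Delta\to P$ be a retraction from $\zeta$. By Lemma \ref{lem:remove}, $R\circ u$ is a pluriharmonic map into $P$ with primitive $F$. All roots of $P$ are inactive. By the case already treated, after shrinking $S$ in the variables other than $w_1$, some chart of $P$ is adapted to $R\circ u$ on $S$. We arrange this for both $\tau_+$ and $\tau_-$.

\smallskip
\textbf{Step 3:} \emph{A chart $\iota$ with $\iota_\infty(\xi)=\zeta$ stays adapted along monotone paths.}
Let $\iota'$ be one of the local charts just chosen. The convex function $a\mapsto d(\iota(a),\iota'(a))$ is bounded, hence non-increasing, in every direction of $\tau$. It is also $2$-Lipschitz. Consider a monotone path on which only $w_1$ varies, with $t_1$ increasing and $\theta_1$ monotone. By \eqref{eq:drift}, $d(u,\iota\circ F)$ increases along it by at most a uniform constant. This holds first for paths in the regular set, and then for all such paths by continuity.

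\smallskip
\textbf{Step 4:} \emph{Changing an adapted chart.}
Let $E$ be a sector of a slice, or a subset of $S$ containing a sector. Suppose that some chart is adapted to $u$ on $E$. We show that it can be chosen with $\iota_\infty(\xi)=\zeta$.

Apply Lemma \ref{lem:piece}(i) with $g=-\la\xi,f\ra$. By Step 2, we get a chart $\iota'$ adapted on $E$ with $\iota'_\infty(\sigma^{-1}\xi)=\zeta$ for some $\sigma\in W$. On $E$, the map $R\circ u$ is at bounded distance from $(R\iota'\sigma^{-1})\circ(\sigma f)$, and $R\iota'\sigma^{-1}$ is a chart of $P$. Compare this with the chart of $P$ found in Step 2. By Lemma \ref{lem:piece}(ii) in $P$, the exponent $\sigma f-\sigma_1f$ is trivial for some $\sigma_1$ fixing $\xi$. The chart $\iota'\sigma^{-1}\sigma_1$ has the required properties.

\smallskip
\textbf{Step 5:} \emph{Conclusion.}
Take a slice of $S$ with $|\vartheta|<\ep/4$. By induction, some chart is adapted on a sector $E$ of this slice. By Steps 4 and 3 for $\tau_+$, some chart is adapted on
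\[
\{\ep/2<\vartheta<3\ep/4,\ t_1>L\}\times E
\]
for a large $L$. Apply Steps 4 and 3 for $\tau_-$ to this set, using segments with $\psi=-2k\ep$. We obtain a chart adapted on $\{|\vartheta|<\ep/2,\ t_1>L'\}\times E$ for some $L'$. This set contains a sector at $(x,\theta^0)$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
\textbf{Step 1:} \emph{Necessity.}
Let $u$ be an equivariant pluriharmonic map at bounded distance from $v$. Apply the interior estimates on balls of radius comparable to the distance to $\Sigma$. They give $|du|_{\omega_0}\le Ce^{CT}$.

On the regular set, $\partial u$ is a holomorphic section of $\Omega^1_X\otimes\fa$ defined up to $W$. For large $k$ it is bounded as a section of $\mathcal E=\Omega^1_{\oX}(k\Sigma)\otimes\fa$. The $W$-invariant polynomials in $\partial u$ therefore extend across the singular set \cite[Lemma 3]{Shi68} and across $\Sigma$. So the branches of $\partial u$ define a compact analytic subset of the total space of $\mathcal E$, finite over $\oX$.

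Resolve a component which dominates $\oX$. Since the projective completion of $\mathcal E$ is K\"ahler, we obtain an alteration $\pi:\overline Y\to\oX$. It carries a meromorphic form $\eta$ with poles over $\Sigma$, which is a branch of $\partial(\pi^*u)$ on some open set. In particular $\eta$ is closed. Near a point of $\pi^{-1}(\Sigma)$, we can thus write $\eta=\partial F$ with
\[
F=\re\varphi+\sum(\lambda_jt_j+c_j\theta_j),
\]
and $F$ is a primitive of $\pi^*u$.

The meromorphic function $\varphi$ is determined up to a holomorphic one. Hence the fractional ideals $\mathcal O+\mathcal O\alpha(\varphi)+\mathcal O\alpha'(\varphi)$, for roots $\alpha,\alpha'$, are globally defined. Make them all locally principal by blowing up over $\Sigma$. Each is then generated locally by one of its three given generators. This says that the exponent $\re\varphi+\sum\lambda_jt_j$ is good and that the polar divisors are totally ordered. By Proposition \ref{prop:converse}, $\pi^*u$ is a Stokes map, and so is $\pi^*v$. By Theorem \ref{A} it is semistable with $Q=0$.

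\smallskip
\textbf{Step 2:} \emph{Sufficiency.}
Theorem \ref{A} gives an equivariant pluriharmonic map at bounded distance from $\pi^*v$. Over a Zariski open set $X^\circ\subset X$ where $\pi$ is a finite covering, it has local branches $u^1,\dots,u^k$.

Let $u_N$ be the $\omega_0$-harmonic map over $\{T\le N\}$ with boundary values $v$. The function $\sum_id(u_N,u^i)$ is bounded and subharmonic over $X^\circ$, so it extends subharmonically. By the maximum principle it is bounded independently of $N$. A subsequence of $u_N$ therefore converges to an equivariant harmonic map $u$ at bounded distance from $v$.

The bounded subharmonic function $\sum_id^2(u,u^i)$ extends to $\oX$, so it is constant. Hence $d^2(u,u^1)$ is locally harmonic. Near each point of a dense open set, $u$ and $u^1$ take values in a common apartment. There $u-u^1$ and $|u-u^1|^2$ are both harmonic, so $u-u^1$ is constant. Thus $dd^cu=0$ on the regular set, and $u$ is pluriharmonic by Lemma \ref{lem:remove}. \qed

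\subsection{Proof of Corollary \ref{C}}
The stabilizer in $G(K)$ of a point at infinity lies in a proper parabolic subgroup. So $\Gamma$ fixes no such point, and Theorem \ref{A} gives $u$.

For (i), take $\pi$, $\eta$ and $F$ as in the proof of Theorem \ref{B}. By Lemma \ref{lem:piece}(ii), the exponent $F-\sum c_j\theta_j-\pi^*f$ is trivial for a suitable choice of $f$ in its $W$-orbit. The form $\partial\theta_j=\frac{\sqrt{-1}}2\,dz_j/z_j$ has purely imaginary residue.

For (ii), the real oriented blow-up of $\oX$ along $\Sigma$ is compact and has fundamental group $\Gamma$. Since $\Delta$ is contractible, its universal cover has a continuous equivariant map to $\Delta$. This is a Stokes map with trivial exponents.

The restriction of the corresponding $u$ to a punctured disk is harmonic and bounded on small sectors. Proposition \ref{prop:model} and Lemma \ref{lem:energy} are local and hold in dimension one. They give $F=c\theta$ with $2\pi|c|=L$. On a finite cover of the half-cylinder with coordinates $(t,\theta)$, they also give
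\[
|du|^2=|c|^2+2\la c,\partial_\theta e_\fc\ra+|de_\fc|^2,\qquad\int|de_\fc|^2<\infty .
\]
The middle term integrates to zero on each circle. So the energy on $\{r<|z|<\frac12\}$ is
\[
2\pi|c|^2\log\frac1r+O(1)=\frac{L^2}{2\pi}\log\frac1r+O(1).
\]
This proves the corollary. \qed

\end{document}
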